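\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cV{\mathcal{V}}
\def\eps{\varepsilon}
\def\gl{\lambda}
\def\gp{\varphi}
\def\gs{\sigma}
\def\dist{\operatorname{dist}}
\def\supp{\operatorname{supp}}
\def\norm#1{\|#1\|}
\def\spk#1{\langle #1\rangle}
\def\step#1#2{\medskip{\it\underline{Step #1:}}\hspace*{1ex}(\textit{#2}).}

\begin{document}
\title[Full expansion for lattice walks in cones]{Full asymptotic expansion of
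the number of\\ lattice walks in polyhedral cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of lattice walks of length $n$ confined to an orthant, or to a more
general rational polyhedral cone, is shown to have a complete asymptotic
expansion in powers of $n$ and $\log n$, with discrete polyharmonic
coefficients. The dimension is arbitrary, and the finite weighted step set is
only required not to lie in a half-space. The resolvent of the walk is treated
as an operator-valued symbol whose twisted homogeneous principal part is the
Dirichlet resolvent of the cone. The terms of lower order come from a flow
equation in an algebra that records all faces of the cone.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with long lattice walks that stay in a cone
$\overline K\subset\R^d$. The steps are taken from a finite set
$\cS\subset\Z^d$ and carry weights $w_h>0$, $h\in\cS$. The weight of a walk is
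the product of the weights of its steps. For $x,y\in\overline K\cap\Z^d$ let
$q_n(x,y)$ be the total weight of the $n$-step walks in $\overline K$ from $x$
to $y$, and let $q_n(x)=\sum_y q_n(x,y)$. Our aim is to expand both sequences
to all orders as $n\to\infty$. We assume neither symmetry nor smallness of the
steps, but only the customary condition
\begin{equation}\label{H}
 \cS\ \text{ is not contained in any half-space }\ \{h:\xi\cdot h\ge0\},
 \quad \xi\ne0.
\end{equation}

The leading term is given by a theorem of {\sc Denisov} and {\sc Wachtel}
\cite{DW}. Up to questions of periodicity and accessibility, $q_n(x,y)$ behaves
like a multiple of $\gamma^n n^{-p-d/2}$, where $p$ is the degree of the
positive harmonic function of the cone; see \cite{BPRT} for the octant. Their
proof couples the walk with a Brownian motion, and a coupling is accurate only
up to a fixed power of $n$. {\sc Chapon}, {\sc Fusy} and {\sc Raschel}
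\cite{CFR} raised the problem of obtaining complete expansions. They treated
Brownian motion and some exactly solvable walks, and observed that the
coefficients of such an expansion have to be discrete polyharmonic functions.

Complete expansions are known on the half-line \cite{BF}, \cite{DTW}. In higher
dimensions they have been extracted from explicit formulas for the generating
function. This was done by {\sc Melczer} and {\sc Wilson} \cite{MW} for step
sets with reflection symmetries, and by {\sc Nessmann} \cite{Ne} for
orbit-summable quadrant walks. The closest work is that of {\sc Elvey Price},
{\sc Nessmann} and {\sc Raschel} \cite{ENR}. They treated certain quadrant walks
with small steps by means of theta functions, and found that logarithms do
occur. To our knowledge the general problem has remained open, already for the
quadrant with large steps and for the octant with small steps.

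We solve it for a class of rational polyhedral cones that contains all convex
ones without lines, as well as their complements. The result,
Theorem~\ref{main}, is
\[ q_n(x,y)\sim\gamma^n\sum_{\zeta^\varpi=1}\zeta^n\sum_{j=0}^\infty
   \sum_{k=0}^{k_j}c_{\zeta,j,k}(x,y)\,n^{-\beta_j}\log^k n,
   \quad\text{as } n\to\infty. \]
Here $\varpi$ is the period of the walk, the coefficients are polyharmonic in
$x$ and in $y$, and the exponents $\beta_j\to\infty$ are built from the
Dirichlet spectra of the tangent cones of $K$. For convex $K$ we obtain the same
kind of expansion for $q_n(x)$, whatever the drift.

The strategy comes from the work of {\sc Gil} \cite{Gil} on the heat trace of
non-self-adjoint cone operators, which rests on the operator-valued symbols of
{\sc Schulze} \cite{Sz}. The spectral parameter is regarded as a covariable, the
dilations of the cone act on the values of the resolvent, and the resolvent is
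decomposed into terms that are homogeneous under this twisted action. The first
term inverts a model operator on the infinite cone. In \cite{Gil} the parameter
tends to infinity and the model is found by freezing coefficients at the tip.
For us the parameter tends to zero and the model is the Dirichlet Laplacian.

A walk is not a differential operator, and a polyhedral cone has singular faces
of every dimension, each with its own boundary layer. So the symbolic Neumann
series of \cite{Gil} has to be replaced. We use instead the flow equation of
{\sc Polchinski} \cite{Po}, which here becomes a heat equation for operators
with a quadratic nonlinearity, and we study it in self-similar variables as in
\cite{BKL}. The boundary layers then never have to be computed.

Section~\ref{algebra} introduces an algebra of families of operators, one for
each tangent cone, in the spirit of the quarter-plane Toeplitz algebra of
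\cite{DH}. In Section~\ref{calculus} we identify the principal symbol of the
resolvent, expand the action of the dilations on the algebra, and set up the
flow. Section~\ref{asymptotics} contains the expansions of the resolvent and of
the number of walks. Three standard tools are collected in the Appendix.

\section{Elements of the polyhedral algebra}\label{algebra}
\subsection{Cones and walks}\label{cones}
We write $X\lesssim Y$ if $X$ is at most a constant times $Y$. The pairing
$\spk{u,u'}=\int uu'$, and its analogue for sequences, is bilinear.

\begin{definition}\label{adm}
A nonempty open cone $K\subset\R^d$ is {\em admissible} if
\begin{enumerate}
\item[(i)] it is the interior of a finite union of closed convex rational
polyhedral cones,
\item[(ii)] $K+\Gamma\subset K$ for some nonempty open convex cone $\Gamma$,
\item[(iii)] it is not invariant under the translations along any line.
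\end{enumerate}
\end{definition}

\begin{example}
An open convex rational polyhedral cone $K_0$ without lines is admissible, with
$\Gamma=K_0$. So is $\R^d\setminus\overline{K_0}$, with $\Gamma=-K_0$. This
covers all orthants and the three-quarter plane.
\end{example}

Near a point $p\in\overline K$ the set $K$ coincides with $p+C$ for a unique
open cone $C$, the {\em tangent cone} at $p$, and $p+C=C$. The letters $C,C'$
always denote tangent cones of $K$. There are finitely many of them, $K$ and
$\R^d$ are among them, and their tangent cones are again tangent cones of $K$.
Each satisfies $\overline C+\Gamma\subset C$. The {\em edge} $E_C$ is the largest
subspace with $C+E_C=C$. It is the intersection of the hyperplanes spanned by
the facets of $C$, so it is rational.

Write $C'\prec C$ if $C'$ is the tangent cone of $C$ at a point of
$\overline C\setminus E_C$. This relation is transitive and implies
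$E_{C'}\supsetneq E_C$. Let $\rho_{C,C'}(x)$ be the distance from $x$ to the
symmetric difference of $C$ and $C'$. It is homogeneous of degree one, invariant
under $E_C$, and positive at the points where $C$ has tangent cone $C'$. By
compactness, for $C\neq\R^d$,
\begin{equation}\label{geom}
 \max_{C'\prec C}\rho_{C,C'}(x)\gtrsim\dist(x,E_C),\quad x\in\overline C.
\end{equation}

Let $L$ be the lattice generated by $\cS$, and $L_0$ the one generated by
$\cS-\cS$. By \eqref{H} both have rank $d$. The group $L/L_0$ is generated by
the common class of the steps, and its order $\varpi$ is the {\em period}.

{\em Until Section~\ref{count} the weights form a probability distribution of
mean zero, and we use linear coordinates in which its covariance matrix is twice
the identity.} Fix a coset $\Lambda$ of $L$, put
$\Lambda_C=\Lambda\cap\overline C$, and define on $\ell^2(\Lambda_C)$
\[ P_Cu(x)=\sum_{h\in\cS,\ x+h\in\Lambda_C}w_h\,u(x+h). \]
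Choose a basis $e_1,\dots,e_d$ of $L$, and a translate $Q$ of $\sum_j[0,1)e_j$
with $\overline Q\subset\Gamma$. The map $Ju=|Q|^{-1/2}\sum_x u(x)1_{x+Q}$ embeds
$\ell^2(\Lambda_C)$ isometrically in $L^2(C)$. Let $A_C=-\Delta$ on $C$ with
Dirichlet conditions. We shall compare
\[ R_C(\gl)=J(1-P_C+\gl)^{-1}J^*\quad\text{and}\quad
   R_{0,C}(\gl)=(A_C+\gl)^{-1}. \]
Functions and operators on $C$ are extended by zero to $\R^d$.

\begin{definition}\label{spectrum}
The {\em boundary spectrum} $\cP\subset[0,\infty)$ is the set of degrees of the
nonzero homogeneous harmonic functions on the cones $C$ that are bounded near
$0$ and vanish on $\partial C$. We put $\cE_0=\cP+\cP+\N_0$. The set $\cE$
consists of $0$ and all finite sums of positive elements of $\cE_0-2$.
\end{definition}

For $d\ge2$, $p\in\cP$ means that $p(p+d-2)$ is a Dirichlet eigenvalue of some
$C\cap S^{d-1}$. Hence $\cP$, $\cE_0$ and $\cE$ have finitely many elements in
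every bounded interval. Taking $C=\R^d$ gives $0\in\cP$, so
$\N_0\subset\cE_0\subset\cE$.

A function $G(\tau)$ with values in a Banach space is said to have an
{\em expansion} with exponents in a given set if there are polynomials $G_\alpha$,
indexed by that set, with
\[ G(\tau)=\sum_{\alpha\le N}\tau^{-\alpha}G_\alpha(\log\tau)+O(\tau^{-N})
   \quad\text{for every } N. \]
It is {\em uniform} in some data if the degrees, the coefficients and the
constants in the remainders are bounded independently of these data. The
coefficients are limits of linear combinations of values of $G$. Thus they
inherit linear or measurable dependence on parameters.

\subsection{Weighted families}
For an operator $b$ on $L^2(\R^d)$ let $|b|_c$ be the supremum of
$\norm{e^{\psi}be^{-\psi}}$ over all real functions $\psi$ with Lipschitz
constant at most $c$. Such weights go back to \cite{CT}. For a family $a=(a_C)$
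of operators $a_C$ on $L^2(C)$ set
\[ \norm{a}_c=\max_C|a_C|_{2c}
   +\max_{C'\prec C}\big|e^{c\rho_{C,C'}}(a_C-a_{C'})\big|_c. \]
For a function $u$ let $|u|=\sup_p\norm{e^{-|x-p|}u}_{L^2}$. For a family
$v=(v_C)$ of functions $v_C$ on $C$ set
\[ \norm{v}=\max_C|v_C|+\max_{C'\prec C}\big|e^{\rho_{C,C'}}(v_C-v_{C'})\big|. \]

\begin{definition}
$\cA$ and $\cV$ are the Banach spaces of families with
$\norm a:=\norm a_1<\infty$ and $\norm v<\infty$, respectively. For $0<\eta\le1$
the closed subspaces $\cA_\eta$ and $\cV_\eta$ consist of the families whose
$C$-component is invariant under translation by $\eta(L_0\cap E_C)$, for every
$C$. For $\eta=0$ we require invariance under all of $E_C$.
\end{definition}

With $\rho=\rho_{C,C'}$ we have
\[ e^\rho(a_Cb_C-a_{C'}b_{C'})=e^\rho(a_C-a_{C'})\,b_C
   +(e^\rho a_{C'}e^{-\rho})\,e^\rho(b_C-b_{C'}). \]
Therefore $\norm{ab}\le\norm a\norm b$, and likewise
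$\norm{av}\le\norm a\norm v$. So $\cA_\eta$ is a Banach algebra with unit
$(1_C)$, acting on $\cV_\eta$. Integrals of families are taken componentwise in
the weak sense. Since the norms are suprema of matrix elements, they can be
estimated under the integral sign. The three lines theorem gives
\begin{equation}\label{interp}
 \norm a\lesssim\norm a_0^{1/2}\norm a_2^{1/2}.
\end{equation}

The group action is $\kappa_\tau u(x)=\tau^{d/2}u(\tau x)$. We abbreviate
\[ a^\tau=\kappa_\tau a\kappa_\tau^{-1},\qquad v^\tau(x)=v(\tau x). \]
Then $A^\tau=\tau^{-2}A$. For $\tau\ge1$ we have
$\norm{a^\tau}\le\norm{a^\tau}_\tau=\norm a$ and $\norm{v^\tau}\lesssim\norm v$.
If $u'$ is supported in a set $X$, then
\begin{equation}\label{off}
\begin{split}
 |\spk{a^\tau_Cu,u'}|&\le\norm a\,\norm{e^{-\tau\dist(\cdot,X)}u}\,\norm{u'},\\
 |\spk{(a^\tau_C-a^\tau_{C'})u,u'}|&\le e^{-\tau\inf_X\rho_{C,C'}}
 \norm a\,\norm{e^{-\tau\dist(\cdot,X)}u}\,\norm{u'}.
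\end{split}
\end{equation}

\section{Parameter-dependent calculus}\label{calculus}
\subsection{The twisted homogeneous principal symbol}
The family $R_0$ satisfies the homogeneity relation
$R_0(\mu/\tau^2)^\tau=\tau^2R_0(\mu)$. We show that it is the principal part of
$R$. Let $H(t)=(e^{-tA_C})$.

\begin{lemma}\label{heat}
For every $c$ there is $c'$ with $\norm{H(t)}_c\lesssim e^{c't}$ for $t>0$.
Moreover, $H(t)\in\cA_0$ is holomorphic in $\Re t>0$ for each norm
$\norm\cdot_c$.
\end{lemma}
\begin{proof}
The kernel of $H_C(t)$ is an integral over the Brownian paths that stay in $C$.
Let $m$ be the largest distance of a path from its starting point $x$. A path
that contributes to only one of $H_C(t)$ and $H_{C'}(t)$ meets the set
$\{\rho_{C,C'}=0\}$, so that $\rho_{C,C'}(x)\le m$. Hence all weighted kernels in
$\norm{H(t)}_c$ are dominated by the free kernel with the factor $e^{2cm}$
inserted. This is a convolution kernel of mass
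$\mathbb E\,e^{2cm}\lesssim e^{c't}$, by Doob's inequality.

Now cut $H_C(t)$ and $H_C(t)-H_{C'}(t)$ into blocks between unit cubes centered
at points $p,p'$. The blocks are holomorphic and bounded by $2$ in $\Re t>0$. For
$1\le t\le2$ and every $c$ they are $O(e^{-c|p-p'|})$ and
$O(e^{-c|p-p'|-c\rho_{C,C'}(p)})$, respectively. Since $c$ is arbitrary, the two
constants theorem extends these bounds to compact subsets of the half-plane.
This gives the second assertion.
\end{proof}

\begin{theorem}\label{principal}
Let $D(\gl)=R(\gl)-R_0(\gl)$. There is $M>0$ such that, for large $\tau$, the
family $\mathsf d(\tau)=\tau^{-2}D(M/\tau^2)^\tau$ belongs to $\cA_{1/\tau}$ and
satisfies $\norm{\mathsf d(\tau)}\lesssim\tau^{-1/4}$.
\end{theorem}
\begin{proof}
The invariance is clear. We have $(1-P_C+\gl)^{-1}=\sum_n(1+\gl)^{-n-1}P_C^n$.
The steps are bounded and centered, so the largest displacement $m$ in $n$ steps
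satisfies $\mathbb E\,e^{4m/\tau}\lesssim e^{c'n/\tau^2}$. The domination
argument of Lemma~\ref{heat}, applied to the walk and to Brownian motion, gives
$\norm{\mathsf d(\tau)}_2\lesssim1$ if $M$ is large. In view of \eqref{interp} it
suffices to prove that the $L^2$ operator norm of $\mathsf d_C(\tau)$ is
$O(\eps^{1/2})$, where $\eps=1/\tau$.

Let $f\in L^2(C)$ be real with $\norm f=1$, let $u=R_{0,C}(M)f$, and write
$T_zu=u(\cdot+z)$. We use the translation argument of \cite{Sa}. For $z\in\Gamma$
the function $u'=u-T_{-z}u$ lies in $H^1_0(C)$. Since $u$ and $T_{-z}u$ have the
same energy,
\[ \norm{\nabla u'}^2+M\norm{u'}^2=2\spk{f,u'}\lesssim|z|. \]
Every vector $z$ is a difference of two vectors of $\Gamma$ of length $O(|z|)$.
Hence
\begin{equation}\label{besov}
 \norm{T_z\nabla u-\nabla u}\lesssim|z|^{1/2},\quad z\in\R^d.
\end{equation}

Let $\Pi$ be the orthogonal projection onto the functions that are constant on
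all cells $\eps(x+Q)$, $x\in\Lambda$. Let $V$ be the subspace of those supported
in the cells with $x\in\Lambda_C$. Put $A_\eps=\eps^{-2}\sum_hw_h(1-T_{\eps h})$.
Then $u_\eps=\tau^{-2}R_C(M/\tau^2)^\tau f$ is the element of $V$ with
\[ \spk{(A_\eps+M)u_\eps,v}=\spk{f,v}\quad\text{for all real } v\in V. \]
Let $\nabla_j=(T_{\eps e_j}-1)/\eps$, let $\partial_j$ be the derivative along
$e_j$, and put $\norm v_\eps=\norm v+\sum_j\norm{\nabla_jv}$. Since $\cS$
generates $L$, we have $\spk{(A_\eps+M)v,v}\gtrsim\norm v_\eps^2$. Since the mean
is zero, the symbol of $A_\eps$ vanishes to second order at the origin. Thus
$A_\eps=\sum_{j,k}\nabla_j^*c_{jk}\nabla_k$, where the $c_{jk}$ are fixed Laurent
polynomials in the shifts $T_{\eps e_i}$. Their values $c^0_{jk}$ at
$(1,\dots,1)$ satisfy $\sum c^0_{jk}\partial_j\partial_k=\Delta$.

Choose $z_0$ with $z_0-Q\subset\Gamma$. Then $\tilde u=\Pi T_{-\eps z_0}u$ lies in
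$V$, and by \eqref{besov}
\[ \tilde u=u+O(\eps),\qquad
   c_{jk}\nabla_k\tilde u=c^0_{jk}\partial_ku+O(\eps^{1/2})\quad\text{in } L^2. \]
For $v\in V$ let $\tilde v$ be the mean of $T_{-\eps z}v$ over $z\in Q$. Then
$\tilde v\in H^1_0(C)$ and $\norm{\tilde v-v}\lesssim\eps\norm v_\eps$. Moreover,
$\partial_j\tilde v$ is a mean of translates of $\nabla_jv$ by vectors of length
$O(\eps)$. Using \eqref{besov} again we get, modulo $O(\eps^{1/2})\norm v_\eps$,
\[ \spk{A_\eps\tilde u,v}\equiv\sum c^0_{jk}\spk{\partial_ku,\partial_j\tilde v}
   =\spk{f-Mu,\tilde v}\equiv\spk{f-M\tilde u,v}. \]
The choice $v=\tilde u-u_\eps$ yields $\norm{\tilde u-u_\eps}\lesssim\eps^{1/2}$.
\end{proof}

\subsection{Expansion of the group action}
The next lemma is a kind of Euler--Maclaurin formula for functions with
polyhedral singularities. We add a variable $x_0\in\R$. A function on an open
subset of $\R^{d+1}$ is called {\em $C$-harmonic} if it is locally in $H^1$, is
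harmonic in $C\times\R$, and vanishes outside $C\times\R$.

\begin{definition}
A {\em test function} on $C$ is a product $\gp(x)=\chi(x)F(x,0)$, where
$\chi\in C_0^\infty(\R^d)$ and $F$ is either $1_{C\times\R}$ or $C$-harmonic near
$\supp\chi\times\{0\}$. A set of test functions is {\em bounded} if each
derivative of $\chi$ is uniformly bounded and, for some $\delta>0$, the diameter
of $\supp\chi$ is at most $1/\delta$, while $F$ is of the stated type and bounded
by $1/\delta$ on the $\delta$-neighborhood of $\supp\chi\times\{0\}$.
\end{definition}

\begin{lemma}\label{EM}
Let $a\in\cA_\eta$ and let $\gp,\gp'$ be test functions on $C$. Then
$\spk{a_C^\tau\gp,\gp'}$ has an expansion with exponents in $\cE_0$. It is uniform
for $\norm a\le1$, $0\le\eta\le1$, and $\gp,\gp'$ in bounded sets.
\end{lemma}
\begin{proof}
We use induction on the codimension $k$ of $E_C$. Only the components $a_C$ and
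$a_{C'}$, $C'\prec C$, will enter, so we prove the lemma for such partial
families. Translations along $E_C$ act on them and preserve norm and periodicity.

\step{1}{Localization}
Fix a small $\delta'>0$. By a partition of unity and \eqref{off} we may assume
that both supports lie in a ball $B(p,\delta')$ with $p\in\overline C$. If
$\dist(p,E_C)/\delta'$ exceeds a constant depending only on $K$, then \eqref{geom}
provides $C'\prec C$ with $\rho_{C,C'}(p)\ge3\delta'$. In that case $\gp$ and
$\gp'$ are test functions on $C'$. By \eqref{off}, replacing $a_C$ by $a_{C'}$
causes an exponentially small error, and the induction hypothesis applies. In
particular, {\em the lemma holds when $\supp\gp'$ keeps a fixed positive distance
from $E_C$}.

In the remaining case $p$ is within $O(\delta')$ of $E_C$. After a translation
along $E_C$ and a fixed dilation, we may assume that the supports lie in $B(0,1)$
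and that the factors $F,F'$ are defined and bounded on the ball of radius $10$.

\step{2}{Averaging}
By Lemma~\ref{harm} all derivatives of $\gp,\gp'$ along $E_C$ are bounded in
$L^2$. So the function $z\mapsto\spk{a^\tau_CT_z\gp,T_z\gp'}$ on $E_C$ has
derivatives bounded independently of $\tau$. For $\eta>0$ it is periodic with
respect to $(\eta/\tau)(L_0\cap E_C)$, which has full rank in $E_C$. Hence it
differs from its mean by $O(\tau^{-N})$ for every $N$. We may therefore average
$a$ over a period and assume that it commutes with all translations along $E_C$.

\step{3}{Decomposition into scales}
Write $x=(x',x'')\in E_C^\perp\times E_C$. Choose a smooth $\omega_0(x')$ that is
$1$ for $|x'|\le1$ and $0$ for $|x'|\ge2$, and put
$\omega_1=-x'\cdot\nabla\omega_0$. Choose a smooth $\omega(x'')$ with integral $1$
and support in the unit ball. On $\supp\gp'$,
\[ 1=\omega_0(\tau x')+\int_1^\tau\omega_1(tx')\frac{dt}t,\qquad
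   1=t^{d-k}\int_{E_C}\omega(t(x''-z))\,dz. \]
With $\gp_{t,z}(x)=\gp(z+x/t)$, a change of variables gives
\begin{gather}\label{scales}
 \spk{a_C^\tau\gp,\gp'}=G_0(1,\tau)+\int_1^\tau G_1(\tau/t,t)\frac{dt}t,\\
 G_i(\gs,t)=t^{-k}\int_{z\in E_C,\,|z|\le2}
 \spk{a_C^\gs\gp_{t,z},\,\omega_i\omega\gp'_{t,z}}\,dz.\notag
\end{gather}
If $k=0$, then $\omega_0=1$ and $G_1=0$, so no induction hypothesis is needed.

\step{4}{Expansion of $G_0$ and $G_1$}
Fix $\chi_1\in C_0^\infty(B(0,4))$ equal to $1$ on $B(0,3)$. Expand $\chi$ at $z$
by Taylor's formula and $F$ by Lemma~\ref{harm}. For $N\in\N$ this gives
\[ \gp_{t,z}=\sum_{\beta\in\cP+\N_0,\ \beta<N}t^{-\beta}\psi_{\beta,z}
   +t^{-N}\psi_{N,t,z}. \]
All functions $\psi$ on the right are $O((1+|x|)^N)$ on $C$, uniformly in $t\ge1$
and $z$. Each $\chi_1\psi$ is a finite sum of test functions from a bounded set,
because the remainder in Lemma~\ref{harm} is again $C$-harmonic. The same holds
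for $\gp'$, with functions $\psi'$.

By \eqref{off} these expansions can be inserted in $G_0(1,\tau)$, which thus has
an expansion with exponents in $\cE_0$. In $G_1$ they produce powers of $t$ times
integrals over $z$ of
\[ \spk{a^\gs_C\chi_1\psi,\omega_1\omega\psi'}
   +\spk{a^\gs_C(1-\chi_1)\psi,\omega_1\omega\psi'}. \]
The first term has a uniform expansion in $\gs$ by Step~1, since $\omega_1=0$ for
$|x'|\le1$. The second is exponentially small in $\gs$ by \eqref{off}. As $N$ is
arbitrary, Lemma~\ref{mellin} applied to \eqref{scales} completes the proof.
\end{proof}

\begin{proposition}\label{dilation}
Let $H=H(1/4)$, $a\in\cA_\eta$ and $v\in\cV_\eta$. As $\gs\to\infty$, the families
$Ha^\gs H$ and $Hv^\gs$ have expansions in $\cA$ and $\cV$, with exponents in
$\cE_0$ and coefficients in $\cA_0$ and $\cV_0$. They are uniform for
$\norm a,\norm v\le1$ and $0\le\eta\le1$.
\end{proposition}
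\begin{proof}
Choose $\vartheta\in C_0^\infty(\Gamma)$ with integral $1$, and define
$\Theta\in\cA_0$ by
\[ \Theta_Cu(x)=1_C(x)\int\vartheta(z)u(x+z)\,dz. \]
The family $a_C=v_C\Theta_C$ lies in $\cA_\eta$, has norm $O(\norm v)$, and
satisfies $Hv^\gs=(Ha^\gs\Theta)\mathbf 1$ with $\mathbf 1=(1_C)\in\cV_0$. So it is
enough to expand $Ha^\gs H'$ for $H'\in\{H,\Theta\}$.

Let $\{\chi_p\}$ be a partition of unity formed by lattice translates of one
function, with $\supp\chi_p\subset B(p,1)$. Put $[u]_p=\norm{e^{-4|x-p|}u}$. By
Lemma~\ref{heat} and Cauchy's estimates, $\norm{A^jH}_4\lesssim c^jj!$ for some
$c$. Hence
\[ F(\cdot,x_0)=\sum_{j=0}^\infty\frac{x_0^{2j}}{(2j)!}A_C^jH_Cu \]
is a $C$-harmonic extension of $H_Cu$, and its $L^2$ norm on the ball of radius $2$
about $(p,0)$ is $O([u]_p)$. By Lemma~\ref{harm} the functions $\chi_pH_Cu/[u]_p$
form a bounded set of test functions. Let $C'\prec C$ and $\rho=\rho_{C,C'}$. For
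$\rho(p)>2$ the same argument applies to
$e^{\rho(p)}\chi_p(H_C-H_{C'})u/[u]_p$. Both statements also hold for $\Theta$,
with $F=1_{C\times\R}$. Consider now, for $\gs\ge4$,
\[ m_C(\gs)=\spk{a_C^\gs\chi_{p'}H'_Cu,\ \chi_pH_Cu'}. \]
We claim that $m_C$ and $e^{\rho(p)}(m_C-m_{C'})$ have expansions whose
coefficients and remainder constants are $O(e^{-3|p-p'|}[u]_{p'}[u']_p)$.

For $|p-p'|>3$ this follows from \eqref{off}, and all coefficients vanish. Let
$|p-p'|\le3$. Lemma~\ref{EM} gives the claim for $m_C$, and so for the difference
when $\rho(p)\le6$. When $\rho(p)>6$, write $m_C-m_{C'}$ as a sum of three terms,
in each of which one of $H$, $H'$, $a$ is replaced by the difference of its two
components. The first two are covered by Lemma~\ref{EM} and the preceding
paragraph. The third is $O(e^{-\gs(\rho(p)-1)}[u]_{p'}[u']_p)$ by \eqref{off}. This
proves the claim.

If $\psi$ has Lipschitz constant at most $2$, then
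$\sum_pe^{-2\psi(p)}[e^\psi u]_p^2\lesssim\norm u^2$. Summing over $p,p'$ and using
the Cauchy--Schwarz inequality, we obtain the expansion of $Ha^\gs H'$ in the norm
of $\cA$. Finally, all derivatives of $H'_Cu$ and $H_Cu'$ along $E_C$ lie in $L^2$.
As in Step~2 above, $\spk{a_C^\gs H'_CT_zu,H_CT_zu'}$ is independent of $z\in E_C$
up to $O(\gs^{-N})$. Hence the coefficients belong to $\cA_0$.
\end{proof}

From now on the families depend on a parameter $\mu$ in the disc
$\mathbb D=\{|\mu|<10\}$. A tilde, as in $\tilde\cA_\eta$ or $\tilde\cV_\eta$,
denotes the corresponding space of bounded holomorphic functions on $\mathbb D$.
For $\gs\ge1$ put $\mathsf e_\gs=\exp(-\frac12(1-\gs^{-2})(A+\mu))$ and
\[ (\cT_\gs a)(\mu)=\gs^2\,\mathsf e_\gs\,a(\mu/\gs^2)^\gs\,\mathsf e_\gs,\qquad
   (\cT'_\gs v)(\mu)=\mathsf e_\gs\,v(\mu/\gs^2)^\gs. \]

\begin{corollary}\label{linear}
For $a\in\tilde\cA_\eta$ and $v\in\tilde\cV_\eta$ the functions $\cT_\gs a$ and
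$\cT'_\gs v$ have expansions on $\gs\ge1$, with exponents in $\cE_0-2$ and $\cE_0$
and coefficients in $\tilde\cA_0$ and $\tilde\cV_0$. They are uniform in $\eta$ and
on bounded sets.
\end{corollary}
\begin{proof}
For $\gs\le2$ both operators are uniformly bounded. For $\gs\ge2$ expand
$a(\mu/\gs^2)$ and $v(\mu/\gs^2)$ in powers of $\gs^{-2}$. By Lemma~\ref{heat},
$\mathsf e_\gs$ is the product, in either order, of $H(1/4)$ and a convergent power
series in $\gs^{-2}$ with coefficients in $\tilde\cA_0$. Now apply
Proposition~\ref{dilation} to the terms and to the remainders.
\end{proof}

\subsection{The flow equation}
We first work on a fixed cone $C$ and omit it from the notation. Let $\gl_0>0$ and
$A_0=A+\gl_0$. Let $G$ be a function of $A$ for which $G^{(0)}=A_0^2G-A_0$ is
bounded. Whenever the inverse exists, put
\[ W[G]=A_0\,D(\gl_0)\big(1-G^{(0)}D(\gl_0)\big)^{-1}A_0. \]
This is a bounded operator from the domain of $A$ to its dual. Directly from the
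definition,
\begin{equation}\label{dyson}
 W[G']-W[G]=W[G](G'-G)W[G']=W[G'](G'-G)W[G].
\end{equation}

\begin{lemma}\label{indep}
The existence and the value of $W[G]$ do not depend on $\gl_0$. If
$\gl\notin(-\infty,0]$, then $R(\gl)$ exists if and only if $W[R_0(\gl)]$ does, and
then $D(\gl)=R_0(\gl)W[R_0(\gl)]R_0(\gl)$.
\end{lemma}
\begin{proof}
Put $\nu=\gl_0-\gl$, $D_0=D(\gl_0)$ and $\Psi=A_0R_0(\gl)=1+\nu R_0(\gl)$. Then
\[ \nu\Psi=A_0^2R_0(\gl)-A_0,\qquad 1-\nu R(\gl_0)=\Psi^{-1}(1-\nu\Psi D_0). \]
This proves the equivalence. The resolvent identity
$1+\nu R(\gl)=(1-\nu R(\gl_0))^{-1}$ gives
$D(\gl)=\Psi D_0(1-\nu\Psi D_0)^{-1}\Psi$, which is the stated formula.

Now let $\gl>0$, $A_1=A+\gl$ and $G^{(1)}=A_1^2G-A_1$. Then
$\Psi G^{(1)}\Psi=G^{(0)}-\nu\Psi$, so
\[ 1-G^{(1)}D(\gl)=\Psi^{-1}(1-G^{(0)}D_0)(1-\nu\Psi D_0)^{-1}\Psi. \]
Hence $D(\gl)(1-G^{(1)}D(\gl))^{-1}=\Psi D_0(1-G^{(0)}D_0)^{-1}\Psi$ whenever
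either side exists. It remains to note that $A_1\Psi=A_0$.
\end{proof}

We apply this to the truncated resolvent $G_s=\int_0^se^{-t(A+\gl)}dt$, which is
entire in $\gl$. With $W=W[G_s]$ and $S=e^{-s(A+\gl)/2}$ define
\[ Y(s,\gl)=SWS,\qquad U(s,\gl)=S(1+WG_s),\qquad Z(s,\gl)=G_s+G_sWG_s. \]
Let $\check U$ be the operator $U$ of the reversed walk. Reversal transposes
$D$ and $W$, so the transpose of $\check U$ is $\check U^{t}=(1+G_sW)S$.

\begin{proposition}\label{flow}
There is $\tau_0$ such that these families exist for $s=\tau^2$ and
$\gl=\mu/\tau^2$, with $\tau\ge\tau_0$ and $\mu\in\mathbb D$. In
$\tilde\cA_{1/\tau}$ the families $U^\tau$ and $\tau^{-2}Z^\tau$ are $O(1)$, and
\begin{equation}\label{apriori}
 b(\tau):=\tau^2\,Y(\tau^2,\mu/\tau^2)^\tau=O(\tau^{-1/4}).
\end{equation}
At fixed $\gl$ we have
\begin{equation}\label{ode}
 \partial_sW=WS^2W,\qquad \partial_s(1+WG_s)=WSU,\qquad
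 \partial_sZ=\check U^{t}U.
\end{equation}
If $\mu$ lies in $\Sigma=\{5<|\mu|<10,\ |\arg\mu|<2\pi/3\}$, then $R(\gl)$ exists and
\begin{equation}\label{recon}
 R(\gl)=Z+\check U^{t}R_0(\gl)\big(1-YR_0(\gl)\big)^{-1}U.
\end{equation}
\end{proposition}
\begin{proof}
Take $\gl_0=M/\tau^2$ and put $r=\int_0^1e^{-t(A+\mu)}dt$. Then $G_s^\tau=\tau^2r$
and
\begin{gather*}
 \tau^2W^\tau=(A+M)\,\mathsf d(\tau)\big(1-r'\mathsf d(\tau)\big)^{-1}(A+M),\\
 r'=(M-\mu)-(A+2M-\mu)e^{-(A+\mu)}+(M-\mu)^2r.
\end{gather*}
By Lemma~\ref{heat} the families $r$, $r'$, $(A+M)e^{-(A+\mu)/2}$ and
\[ (A+M)r=1-e^{-(A+\mu)}+(M-\mu)r \]
belong to $\tilde\cA_0$. Existence and the bounds now follow from
Theorem~\ref{principal} by a Neumann series.

By Lemma~\ref{indep} we may keep $\gl_0$ fixed when differentiating in $s$. Since
$\partial_sG_s=S^2$, the first equation in \eqref{ode} follows from \eqref{dyson}.
The other two follow from the first by the product rule.

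For $\mu\in\Sigma$ and large $\tau$, the operator $T=W[R_0(\gl)]$ and the inverse in
\eqref{recon} exist on $L^2$, again by Neumann series. Put $G'=R_0-G_s=SR_0S$ and
$X=G'+G'TG'$. By \eqref{dyson} we have $XW=G'T$, $WX=TG'$ and $WXW=T-W$. Therefore
\[ R=R_0+R_0TR_0=Z+(1+G_sW)X(1+WG_s). \]
Also $STS=Y+YR_0STS$ by \eqref{dyson}, so $X=SR_0(1-YR_0)^{-1}S$.
\end{proof}

\section{Asymptotics of walks}\label{asymptotics}
\subsection{Expansion of the resolvent}
A family $f=(f_C)$ of bounded functions on the sets $\Lambda_C$ is called
{\em regular} if $f_C$ is invariant under $L_0\cap E_C$ and
$|f_C-f_{C'}|\lesssim e^{-c\rho_{C,C'}}$ for all $C'\prec C$ and some $c>0$. A set
of such families is bounded if $c$ and the bounds can be chosen uniformly. For
$\tau\ge\max(1,1/c)$ the families $(Jf)^\tau$ are then bounded in $\cV_{1/\tau}$,
and we enlarge $\tau_0$ accordingly. An exponentially decreasing function on
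$\Lambda_K$ defines a regular family, the other components being zero.

\begin{theorem}\label{symbol}
Let $f$ be regular. The symbol $b(\tau)$ from \eqref{apriori} and
\[ v(\tau)=\big(U(\tau^2,\mu/\tau^2)Jf\big)^\tau \]
have expansions with exponents in $\cE$ and coefficients in $\tilde\cA_0$ and
$\tilde\cV_0$, respectively. The second is uniform for $f$ in bounded sets.
\end{theorem}
\begin{proof}
Integrate the first two equations of \eqref{ode} from $\tau_0^2$ to $\tau^2$.
Multiply by $e^{-\tau^2(A+\gl)/2}$, on both sides in the first case and on the left
in the second. Substituting $s=t^2$ and applying the dilation, we get
\begin{align}
 b(\tau)&=\cT_{\tau/\tau_0}b(\tau_0)
   +2\int_{\tau_0}^\tau\cT_{\tau/t}\big(b(t)^2\big)\frac{dt}t,\label{duh1}\\
 v(\tau)&=\cT'_{\tau/\tau_0}v(\tau_0)
   +2\int_{\tau_0}^\tau\cT'_{\tau/t}\big(b(t)v(t)\big)\frac{dt}t.\label{duh2}
\end{align}
Suppose that $b=b_N+O(\tau^{-N})$ for some $N\ge1/4$, where $b_N$ is a finite sum of
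terms $\tau^{-\alpha}\log^k\tau$ with $\alpha\in\cE$ and coefficients in
$\tilde\cA_0$. By \eqref{apriori} this holds for $N=1/4$ with $b_N=0$. Both $b$ and
$b_N$ are $O(\tau^{-1/4})$, so
\[ b(t)^2=b_N(t)^2+O(t^{-N-1/4}), \]
and the remainder lies in $\tilde\cA_{1/t}$. Corollary~\ref{linear} is uniform in
$\eta$, so Lemma~\ref{mellin} applies to \eqref{duh1}. It shows that, up to
$O(\tau^{-N-1/8})$, $b$ is a finite sum of such terms with exponents in
$(\cE_0-2)\cup\cE$. The terms with exponents below $1/4$ vanish by \eqref{apriori},
and all other exponents lie in $\cE$. We have thus replaced $N$ by $N+1/8$, and the
assertion for $b$ follows by induction.

For $v$ we start from $v=O(1)$. If $v$ has been expanded up to $O(\tau^{-N})$, then
$bv$ is expanded up to $O(\tau^{-N-1/4})$, and \eqref{duh2} gives $v$ up to
$O(\tau^{-N-1/8})$. All estimates are uniform in $f$.
\end{proof}

Write $P=P_K$. Since the steps are bounded, $e^\psi Pe^{-\psi}$ is close to $P$ when
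$\psi$ has a small Lipschitz constant. Hence, for $f$ bounded and $g$ exponentially
decreasing, $\spk{(1-P+\gl)^{-1}f,g}$ is defined and holomorphic wherever $1-P+\gl$
is invertible on $\ell^2(\Lambda_K)$.

\begin{theorem}\label{resolvent}
Let $f$ be regular and let $g$ be exponentially decreasing on $\Lambda_K$. There are
polynomials $\Phi_\alpha$ such that
\[ \spk{(1-P+\gl)^{-1}f_K,g}\sim\sum_{\alpha\in\cE}
   \gl^{(\alpha-d)/2-1}\,\Phi_\alpha(\log\gl) \]
as $\gl\to0$ in $|\arg\gl|<2\pi/3$, uniformly for $f$ and $g$ in bounded sets.
\end{theorem}
\begin{proof}
Define $\check v(\tau)$ like $v(\tau)$, from $\check U$ and $g$. It lies in the
closed subspace of families whose components vanish for $C\ne K$. By \eqref{geom},
any family $v'$ in this subspace satisfies $|e^{c|x|}v'_K|\lesssim\norm{v'}$ for some
$c>0$. So it pairs continuously with all functions $u$ for which $|u|<\infty$. Below
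we use only $K$-components.

Let $\gl=\mu/\tau^2$ with $\mu\in\Sigma$. By \eqref{recon} and the last equation of
\eqref{ode}, the quantity to be expanded is
\begin{multline}\label{three}
 \spk{Z(\tau_0^2,\gl)Jf,Jg}
 +2\int_{\tau_0}^\tau t^{d+2}\spk{v(t),\check v(t)}(\mu t^2/\tau^2)\,\frac{dt}t\\
 +\tau^{d+2}\big\langle R_0(\mu)(1-b(\tau)R_0(\mu))^{-1}v(\tau),
 \check v(\tau)\big\rangle.
\end{multline}
The first term is holomorphic near $\gl=0$. In the second,
$\spk{v(t),\check v(t)}$ has an expansion in the bounded holomorphic functions on
$\mathbb D$, by Theorem~\ref{symbol}. Evaluation at $\mu/\gs^2$ has a Taylor
expansion in $\gs^{-2}$, so Lemma~\ref{mellin} applies.

For the third term, let $\psi$ have Lipschitz constant at most $1$. The numerical
range of the form of $e^\psi Ae^{-\psi}$ lies in $\{\Re z\ge(\Im z)^2/4-1\}$, and
this set has positive distance from $-\Sigma$. Hence $|R_0(\mu)|_1\lesssim1$. This
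justifies applying \eqref{recon} to the bounded function $Jf$. It also allows us to
expand the third term by a Neumann series, \eqref{apriori} and
Theorem~\ref{symbol}.

Thus \eqref{three} has an expansion in $\tau$ with exponents in $\cE-d-2$, uniformly
for $\mu\in\Sigma$, and with holomorphic coefficients. Substituting
$\tau^2=\mu/\gl$, we obtain the asserted formula with polynomials whose coefficients
are holomorphic in $\mu$. But \eqref{three} depends only on $\gl$. By uniqueness of
expansions, these coefficients are constant along the rays in $\Sigma$. Hence they
are constant.
\end{proof}

\subsection{Asymptotic expansion of the number of walks}\label{count}
We return to arbitrary positive weights and put $\hat w(\xi)=\sum_hw_he^{\xi\cdot h}$.
By \eqref{H} this function is strictly convex and tends to infinity as
$|\xi|\to\infty$. For convex $K$ let
$K^*=\{\xi:\xi\cdot x\ge0\text{ for all }x\in K\}$. That the minimum of $\hat w$ on
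$K^*$ is the growth rate of $q_n(x)$ was found by {\sc Garbit} and {\sc Raschel}
\cite{GR}. Let $\mathsf P$ be the matrix $(q_1(x,y))$.

\begin{theorem}\label{main}
Let $K$ be an admissible cone, and let the finite weighted step set $\cS$ satisfy
\eqref{H}. Consider one of the following cases:
\begin{enumerate}
\item[(a)] $q_n=q_n(x,y)$, and $\xi$ minimizes $\hat w$ on $\R^d$;
\item[(b)] $q_n=q_n(x)$, the drift $\sum_hw_hh$ is zero, and $\xi=0$;
\item[(c)] $q_n=q_n(x)$, the cone $K$ is convex, and $\xi$ minimizes $\hat w$ on
$K^*$.
\end{enumerate}
Put $\gamma=\hat w(\xi)$. Define $\cE$ as in Definition~\ref{spectrum}, in
coordinates in which the distribution $w_he^{\xi\cdot h}/\gamma$ has twice the
identity as covariance matrix. Let $\beta_0<\beta_1<\cdots$ be the numbers
$\beta\ge0$ with $2\beta+d\in\cE$.

Then there are integers $k_j$, independent of the endpoints, and functions
$c_{\zeta,j,k}$ of the endpoints such that, for fixed endpoints and every $N$,
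\[ \gamma^{-n}q_n=\sum_{\zeta^\varpi=1}\zeta^n\sum_{\beta_j\le N}\sum_{k=0}^{k_j}
   c_{\zeta,j,k}\,n^{-\beta_j}\log^kn+O(n^{-N}),\quad\text{as } n\to\infty. \]
As a function of $x$, each coefficient satisfies
$(\mathsf P-\gamma\zeta)^{\lfloor\beta_j\rfloor+1}c_{\zeta,j,k}=0$. In case {\rm(a)}
the same holds in $y$ with the transpose of $\mathsf P$.
\end{theorem}

\begin{proof}
Let $X_n$ be the random walk with step distribution $w_he^{\xi\cdot h}/\gamma$
starting at $x$. It stays in $\Lambda=x+L$, which is one of finitely many cosets. Let
$T_C$ be its exit time from $\overline C$. Then
\[ q_n=\gamma^ne^{\xi\cdot x}\,\mathbb E\,[f(X_n);\,T_K>n], \]
where $f(x')=e^{-\xi\cdot x'}$ in cases (b) and (c), and
$f=e^{-\xi\cdot y}1_{\{y\}}$ in case (a).

\step{1}{Centered walks}
Suppose that $X_n$ has mean zero. Let $f$ be a regular family. Let $g_z$ be
holomorphic near $|z|\le1$, with values in the Banach space of functions that are
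$O(e^{-c|x'|})$ on $\Lambda_K$. We claim that the Taylor coefficients of
\[ \mathcal G(z)=\spk{(1-zP)^{-1}f_K,g_z} \]
have an expansion of the asserted form, with exponents in $(\cE-d)/2$.

The operator $P$ is a compression of a convolution. So its spectrum lies in the
convex hull of the values of the characteristic function of a step. A point of
modulus one in this hull is a value at a frequency $\theta$ for which all
$e^{i\theta\cdot h}$, $h\in\cS$, coincide. It is therefore a root of unity $\zeta$
with $\zeta^\varpi=1$. Hence $\mathcal G$ is holomorphic near all points of the
closed unit disc other than these roots.

For each such $\zeta$ there is an $L_0$-periodic function $e_\zeta$ of modulus one on
$\Lambda$ with $e_\zeta(x'+h)=\zeta e_\zeta(x')$ for $h\in\cS$. Then
$e_\zeta^{-1}Pe_\zeta=\zeta P$, so
\[ \mathcal G(z)=(1+\gl)\spk{(1-P+\gl)^{-1}e_\zeta^{-1}f_K,\,e_\zeta g_z},
   \qquad\gl=\frac{1-\zeta z}{\zeta z}. \]
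The family $e_\zeta^{-1}f$ is regular. Expand $g_z$ at $z=1/\zeta$ by Taylor's
formula, and apply Theorem~\ref{resolvent} to the terms and to the remainder. The
claim now follows from Theorem~\ref{transfer}.

Taking $g_z=1_{\{x\}}$ we obtain the expansion in case (a). We also obtain it in case
(b), since $(1_{\Lambda_C})$ is regular.

\step{2}{Exponential weights}
Let $K$ be convex and $\xi\in K^*$. Put $f_C(x')=e^{-\xi\cdot x'}$ on $\Lambda_C$ if
$\xi$ vanishes on $E_C$, and $f_C=0$ otherwise. We check that this family is regular.
It is bounded because $\overline C=\overline K+E_C$. The estimate for $f_C-f_{C'}$ is
obvious unless $\xi$ vanishes on $E_C$ but not on $E_{C'}$. In that case let
$p\in\overline C$ have tangent cone $C'$. It lies in the relative interior of a face
spanning $E_{C'}$, so $\xi\cdot p>0$. For $x'\in C$ the point $x'-tp$ stays in $C'$,
and it is outside $C$ once $t>\xi\cdot x'/\xi\cdot p$. Hence
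$\rho_{C,C'}(x')\lesssim\xi\cdot x'$, as required.

\step{3}{Arbitrary drift}
In case (c) let $m$ be the mean step of $X_n$. Minimality of $\xi$ on $K^*$ gives
$m\in\overline K$ and $\xi\cdot m=0$. Let $C$ be the tangent cone at $m$. Then $\xi$
vanishes on $E_C$. Denote passage to the quotient $\R^d/E_C$ by a dot. The walk
$\dot X_n$ is centered and satisfies \eqref{H}, and its period divides $\varpi$. The
cone $\dot C$ is convex and admissible, and its boundary spectrum is contained in
$\cP$. By the Markov property at time $T_K$,
\begin{gather*}
 \sum_{n\ge0}z^n\,\mathbb E\,[f(X_n);\,T_K>n]=\spk{(1-zP_{\dot C})^{-1}\dot f,g_z},\\
 g_z(x')=1_{\{\dot x\}}(x')-\sum_{j\ge1}z^j\,\mathbb P(T_K=j<T_C,\ \dot X_j=x').
\end{gather*}
On the event $T_K=j<T_C$, the point $X_j$ violates one of the defining inequalities
$\ell\ge0$ of $\overline K$ for which $\ell(m)>0$. This has probability $O(e^{-cj})$
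by Hoeffding's inequality. Since $|X_j-x|\lesssim j$, the function $g_z$ is as in
Step~1. Steps~1 and~2, applied in the quotient, give the expansion. If the quotient is
a point, the generating function is $g_z/(1-z)$ and the expansion is immediate.

\step{4}{The coefficients}
The expansions obtained are unique, as one sees by restricting $n$ to residue classes
modulo $\varpi$. Since $\gamma^{-n}q_n$ is bounded, there are no terms with
$\beta<0$. The bounds for the powers of the logarithm do not depend on the endpoints,
because Theorem~\ref{resolvent} is uniform and bilinear in $(f,g)$. Finally, insert
the expansion in $q_{n+1}=\mathsf Pq_n$ and expand $(n+1)^{-\beta}\log^k(n+1)$ in
terms of $n$. This shows that $(\mathsf P-\gamma\zeta)c_{\zeta,j,k}$ is a linear
combination of coefficients $c_{\zeta,i,l}$ with $\beta_i\le\beta_j-1$. Induction on
$\lfloor\beta_j\rfloor$ gives the last assertion. The argument in $y$ is the same.
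\end{proof}

\begin{example}
Let $d=2$, and let $\theta$ be the opening angle of $K$ in the coordinates of the
theorem. Then $\cP=\N_0\cup(\pi/\theta)\N$. So for any step set satisfying \eqref{H},
in the quadrant or in the three-quarter plane, the exponents of $q_n(x,y)$ satisfy
$2\beta_j\in\Z+(\pi/\theta)\N_0$.
\end{example}

\begin{remark}
The set $\cE$ is an upper bound for the exponents, and we do not decide which
coefficients are nonzero. Whenever the local limit theorem of \cite{DW} applies, it
identifies the first nonzero term in case (a). By \cite{ENR} the logarithms cannot be
omitted in general.
\end{remark}

\renewcommand\thesubsection{\Alph{subsection}}
\renewcommand\thetheorem{\Alph{subsection}.\arabic{theorem}}
\section{Appendix}
\subsection{Mellin convolutions}
\setcounter{theorem}{0}
The following is an elementary form of the singular asymptotics lemma of
{\sc Br\"uning} and {\sc Seeley} \cite{BS}. As in the radial integrals of \cite{Gil},
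a logarithm is created when two exponents coincide.

\begin{lemma}\label{mellin}
For $\gs\ge1$ and $t\ge\tau_0\ge1$ let
\[ G(\gs,t)=\sum_{\beta,l}t^{-\beta}\log^lt\;G_{\beta,l}(\gs)+t^{-N}G_N(\gs,t), \]
the sum being finite. Suppose that the $G_{\beta,l}$ and $G_N(\cdot,t)$ have expansions
on $\gs\ge1$, uniformly in $t$, with coefficients in a closed subspace $X_0$. Then for
every $N'<N$ the integral $\int_{\tau_0}^\tau G(\tau/t,t)\,dt/t$ is, up to
$O(\tau^{-N'})$, a finite sum of terms $\tau^{-\alpha}\log^k\tau$. Each $\alpha$ is one
of the $\beta$ or an exponent of the expansions in $\gs$. If the $G_{\beta,l}$ take
values in $X_0$, then the coefficients lie in $X_0$. The conclusion is uniform in any
data in which the hypotheses are.
\end{lemma}
\begin{proof}
Expand $G_{\beta,l}$ with a remainder $O(\gs^{-N_1})$, where $N_1>\max(N,\beta)$. The
products of powers and logarithms are integrated explicitly. In the remainder,
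substitute $t=\tau/\gs$ and extend the integral over $\gs$ to infinity. This gives
$\tau^{-\beta}$ times a polynomial in $\log\tau$, with error $O(\tau^{-N})$.

Expand $G_N$ with a remainder $O(\gs^{-N'})$, which contributes $O(\tau^{-N'})$. The
other terms are $(\tau/t)^{-\alpha}\log^k(\tau/t)\,t^{-N}c(t)$ with $c$ bounded and
$\alpha\le N'$. Extending the integral over $t$ to infinity gives $\tau^{-\alpha}$ times
a polynomial in $\log\tau$, with error $O(\tau^{-N})$.
\end{proof}

\subsection{Harmonic functions near an edge}
\setcounter{theorem}{0}
\begin{lemma}\label{harm}
Let $F$ be $C$-harmonic on a ball $B\subset\R^{d+1}$, with $\norm F_{L^2(B)}\le1$. Let
$B'$ be a smaller concentric ball. Then $F$ and each of its derivatives along
$E_C\times\R$ are bounded on $B'$. If the center $X_0$ lies in $E_C\times\R$, then for
every $N$
\[ F(X_0+X)=\sum_{\beta\in\cP+\N_0,\ \beta<N}F_\beta(X)+O(|X|^N)
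   \quad\text{for } X_0+X\in B', \]
where $F_\beta$ is $C$-harmonic, homogeneous of degree $\beta$, and $O(|X|^\beta)$. The
constants do not depend on $F$ or on the center.
\end{lemma}
\begin{proof}
The function $|F|$ is subharmonic, so it is controlled by its quadratic means.
Difference quotients along $E_C\times\R$ are $C$-harmonic, and are locally bounded in
$L^2$ by Caccioppoli's inequality. Iteration gives the first assertion.

Separation of variables gives $F(X_0+X)=\sum_jc_j|X|^{\beta_j}\phi_j(X/|X|)$, where the
$\phi_j$ are the Dirichlet eigenfunctions of $(C\times\R)\cap S^d$ and $\beta_j\ge0$. The
terms are orthogonal on every ball about $0$. So the quadratic mean over $|X|<r$ of the
part with $\beta_j\ge N$ is $O(r^N)$, and subharmonicity gives the pointwise bounds.
Finally, $\partial_{x_0}^jF_\beta$ is bounded near $0$ and homogeneous of degree
$\beta-j$, so it vanishes for $j>\beta$. Thus $F_\beta$ is a polynomial in $x_0$. Its
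leading coefficient is a homogeneous harmonic function on $C$ vanishing on $\partial C$,
whence $\beta\in\cP+\N_0$.
\end{proof}

\subsection{Singularity analysis}
\setcounter{theorem}{0}
We use the theorem of {\sc Flajolet} and {\sc Odlyzko} \cite{FO} in the following form;
see also \cite[Sections VI.2--VI.5]{FS}.

\begin{theorem}\label{transfer}
Let $\mathcal G$ be holomorphic near every point of the closed unit disc except finitely
many points $1/\zeta$ of the unit circle. Suppose that near each of these it continues
to a sector $|\arg(1-\zeta z)|\le\phi$ with $\phi>\pi/2$, and has there a complete
expansion in terms $(1-\zeta z)^\alpha\log^k(1-\zeta z)$, with real $\alpha\to\infty$.
Then its $n$-th Taylor coefficient has a complete expansion in the terms
$\zeta^nn^{-\alpha-1-j}\log^ln$, with $j\in\N_0$ and $0\le l\le k$.
\end{theorem}

\end{document}
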